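# Kolmogorov's uniform limit theorem and the central limit problem for non-homogeneous Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Kolmogorov's second uniform limit theorem to non-homogeneous Markov chains. Suppose that time splits into intervals such that the maximal correlation across each interval is at most $\varepsilon$, and the sum over each interval exceeds $\varepsilon$ in absolute value with probability at most $\varepsilon$. Then the total sum is within Lévy distance $C\varepsilon\ln(1/\varepsilon)$ of an infinitely divisible law. The constant is absolute, no moments are assumed, and the rate is optimal even for independent variables. For triangular arrays we also give necessary and sufficient conditions for convergence to any prescribed law, in the full regime of Dobrushin's theorem.

## 1 Introduction and notations

Dobrushin [Do] determined how fast the ergodicity coefficient of a non-homogeneous Markov chain may degenerate before the central limit theorem fails; see also [SV]. Lifshits [Li] and Peligrad [Pe] proved theorems of this kind for the maximal coefficient of correlation, which covers many more chains. These results give sufficient conditions for a normal limit when the variances are finite.

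For independent summands the theory is much more complete. All limit laws of negligible arrays are known, with necessary and sufficient conditions for each [GK]. Moreover, by Kolmogorov's second uniform limit theorem [Ko], every sum of negligible terms is close to an infinitely divisible law, whether or not it converges. Our aim is to prove both statements for non-homogeneous Markov chains.

Let $(\xi_i)_{0\le i\le n}$ be a Markov chain with arbitrary measurable state spaces. For real measurable functions $f_i$, put
$$X_i=f_i(\xi_{i-1},\xi_i),\qquad S_j=X_1+\dots+X_j .$$
The maximal correlation $\rho(\mathcal A,\mathcal B)$ of two $\sigma$-fields is the supremum of $|\mathrm{corr}(f,g)|$ over $f\in L_2(\mathcal A)$, $g\in L_2(\mathcal B)$. It is $0$ if either field is trivial. For a Markov chain, the maximal correlation between the past up to $i$ and the future from $j\ge i$ equals $\rho(\xi_i,\xi_j)$, and this quantity is submultiplicative [Br, Theorems 7.2 and 7.4]. As in [Pe], set
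$$\lambda=1-\max_i\rho(\xi_{i-1},\xi_i).$$
Dobrushin's ergodicity coefficient is at most $2\lambda$ [SV, Lemma 4.1], so our results apply under his conditions as well.

Write $\Delta(S)$ for the Lévy distance from the law of $S$ to the set of infinitely divisible laws. For independent $X_i$ with $P(|X_i|>\varepsilon)\le\varepsilon$, Kolmogorov bounded $\Delta(S_n)$ by a power of $\varepsilon$. Zaitsev and Arak [ZA] found the exact order,
$$\sup\Delta(S_n)\asymp\varepsilon\ln(1/\varepsilon),\tag{1}$$
where the supremum is over all $n$ and all such distributions. See [GZ] for the history. We show that (1) persists for Markov chains when negligibility is required over the time the chain needs to forget its state.

Later work on non-homogeneous chains has given rates in the central limit theorem and local limit theorems under boundedness or moment assumptions [DMR, DH, DS]. Non-normal limits have been studied mainly for stationary rows [Sa, Ja, JKO, EJV]. The uniform approximations under dependence that we know of concern special models, such as the Markov binomial law [CN]. Infinite divisibility of weak limits under mixing is a familiar consequence of Bernstein's blocking method. That method discards summands, and the discarded part need not be small when the sums are not tight. We use three other tools:

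1. A smoothness estimate, in $3/2$-variation, valid uniformly over all Lévy measures.
2. A decomposition of $S_n$ into rare clusters and a bounded part with nondegenerate variance.
3. A covariance inequality for convolutions of random signed measures.

They are combined by an interpolation in the spirit of Stein's method [Ba], with a telescoping over distances as in [Ti].

Section 2 contains the results, Sections 3 and 4 the first two tools, and Section 5 the proofs. The covariance inequality is proved in the Appendix. The letters $c,C$ denote positive absolute constants, and $\|\cdot\|$ is the $L_2$ norm. Products of measures are convolutions.

## 2 Results

**Theorem 1.** *Let $0<q\le1/2$, $\tau\ge0$ and $\ell=\ln(1/q)$. Suppose there are integers $0=t_0<\dots<t_N=n$ and constants $s_k$ such that, for every $k$,*
$$\rho(\xi_{t_{k-1}},\xi_{t_k})\le q,\qquad P(|S_{t_k}-S_{t_{k-1}}-s_k|>\tau)\le q.\tag{2}$$
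*Then there is an infinitely divisible distribution function $D$ such that, for all $x$,*
$$D(x-C\tau\ell)-Cq\ell\le P(S_n\le x)\le D(x+C\tau\ell)+Cq\ell .\tag{3}$$
*In particular, if $q=\tau=\varepsilon$, then $\Delta(S_n)\le C\varepsilon\ln(1/\varepsilon)$. If $\tau=0$, then $D$ can be taken to be a shifted compound Poisson law.*

By (1), the bound on $\Delta(S_n)$ is optimal. The intervals may have different lengths, and individual steps may have maximal correlation $1$. Thus the theorem also covers functions of several consecutive states. When $q$ and $\tau$ vary separately, [ZA] gives $Cq$ in place of $Cq\ell$ for independent variables; we do not prove this refinement.

**Corollary 2.** *Suppose $P(|X_i|>\varepsilon)\le\varepsilon$ for all $i$, where $0<\varepsilon\le\lambda/2$. Then*
$$\Delta(S_n)\le C\,\frac{\varepsilon}{\lambda}\,\ln^2\frac{\lambda}{\varepsilon}.$$
*For every such pair $(\varepsilon,\lambda)$ there is a two-state example with $\Delta(S_n)\ge c\,\varepsilon/\lambda$.*

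So the worst-case distance tends to zero if and only if $\varepsilon/\lambda\to0$. For fixed $\lambda$, (1) shows that one logarithm is needed. We do not know whether the second is.

We turn to triangular arrays $X_{n,i}=f_{n,i}(\xi_{n,i})$, $1\le i\le n$. Each row is a Markov chain with coefficient $\lambda_n$, and $X_{n,i}=0$ for other $i$. Given integers $m_n$, let $Y_{n,j}=X_{n,j+1}+\dots+X_{n,j+m_n}$ for $j\in\mathbb Z$. The negligibility condition is
$$m_n\lambda_n\to\infty,\qquad \max_jP(|Y_{n,j}|>\delta_n)\le\delta_n\to0 .\tag{4}$$
If $P(|X_{n,i}|>\varepsilon_n)\le\varepsilon_n$ and $\varepsilon_n/\lambda_n\to0$, then (4) holds with $m_n=\lceil(\varepsilon_n\lambda_n)^{-1/2}\rceil$ and $\delta_n=m_n\varepsilon_n$. Define numbers $a_{n,j},\gamma_n$ and a measure $\nu_n$ on $\mathbb R\setminus\{0\}$ by
$$a_{n,j}=E\big(Y_{n,j}\,\big|\,|Y_{n,j}|\le\delta_n\big),\qquad\gamma_n=\frac1{m_n}\sum_ja_{n,j},\qquad\nu_n=\frac1{m_n}\sum_jP(Y_{n,j}-a_{n,j}\in\cdot\,).$$

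**Theorem 3.** *Assume (4), and let $c_n$ be constants. Then $S_n-c_n$ converges in distribution if and only if there are a finite measure $G$ and a number $\gamma$ such that*
$$\frac{y^2}{1+y^2}\,\nu_n(dy)\to G\ \text{ weakly},\qquad\gamma_n-c_n+\int\frac{y}{1+y^2}\,\nu_n(dy)\to\gamma .$$
*The limit then has characteristic function*
$$\exp\Big\{i\gamma t+\int\Big(e^{ity}-1-\frac{ity}{1+y^2}\Big)\frac{1+y^2}{y^2}\,G(dy)\Big\}.$$

**Corollary 4.** *(a) Under (4), $S_n-c_n$ converges to $N(0,1)$ for some constants $c_n$ if and only if $\int_{|y|\le1}y^2\,d\nu_n\to1$ and $\nu_n(|y|>r)\to0$ for every $r>0$.*

*(b) If $EX_{n,i}=0$, $|X_{n,i}|\le C_n$, $\sigma_n^2=\operatorname{var}S_n$ and $C_n/(\lambda_n\sigma_n)\to0$, then $S_n/\sigma_n$ converges to $N(0,1)$.*

Part (b) is Theorem 1 of [Pe] without the factor $1+|\ln\lambda_n|$. For variances bounded above and below, a sufficient condition free of logarithms is already in [Li].

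## 3 Smoothing by infinitely divisible laws

For a finite signed measure $\mu$ on $\mathbb R$, let
$$[\mu]_p=\sup\Big(\sum_j|\mu(I_j)|^p\Big)^{1/p},$$
the supremum being over finite families of disjoint intervals. Thus $[\mu]_1$ is the total variation, $[\mu]_\infty=\sup_I|\mu(I)|$, and $[\mu\mu']_p\le[\mu]_p[\mu']_1$. For atomless measures, Young's inequality [Yo] gives
$$[\mu\mu']_\infty\le C_p[\mu]_p[\mu']_p\qquad(1\le p<2).\tag{5}$$
The next estimate replaces the derivative bounds available in normal approximation.

**Proposition 5.** *Let $H$ be the convolution of a nondegenerate normal law and a compound Poisson law with Lévy measure $\nu$. Then $d(y)=[H(\delta_y-\delta_0)]_{3/2}$ satisfies $\int d^2\,d\nu\le C$.*

**Proof.** Put $H_y=H\delta_y$. Let $\mathcal P_j$ be the partition of $\mathbb R$ into $2^j$ intervals of equal $H$-mass, and let
$$h_j(y)^2=\sum_{I\in\mathcal P_j}\big(\sqrt{H_y(I)}-\sqrt{H(I)}\big)^2 .$$
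We first bound $h_j$ by a Poisson version of the entropy argument in [IMR]. Realize $H$ as the law of $Z=Z_0+\sum y_i$, where $Z_0$ is normal and $(y_i)$ is an independent Poisson process of intensity $\nu$. Fix $I\in\mathcal P_j$ and put $r(y)=H_y(I)/H(I)$. Mecke's formula and Jensen's inequality give
$$\int r\ln r\,d\nu=E\Big(\sum\ln r(y_i)\,\Big|\,Z\in I\Big)\le\ln\Big(2^jE\prod r(y_i)\Big)=j\ln2+\int(r-1)\,d\nu .$$
Since $r\ln r-r+1\ge(\sqrt r-1)^2$, averaging over $I$ yields $\int h_j^2\,d\nu\le j$.

Now fix $y$ with $d=d(y)>0$. Put $\mu=H_y-H$ and $v_j=(\sum_{I\in\mathcal P_j}|\mu(I)|^{3/2})^{2/3}$. We have $H_y(I)\le2^{-j}+d$ on $\mathcal P_j$, so Hölder's inequality with $\frac23=\frac12+\frac16$ gives
$$v_j\le2h_j\,(2^{-j}+d)^{1/3}.$$
Every interval is a union of at most two cells of each $\mathcal P_j$, $1\le j\le J$, and at most two pieces of cells of $\mathcal P_J$. The total variation of $\mu$ on $I\in\mathcal P_J$ is at most $|\mu(I)|+2^{1-J}$. Hence, by Minkowski's inequality,
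$$d\le4\sum_{j\le J}v_j+4\cdot2^{-J/3}.$$
Take the least $J$ with $2^{-J/3}\le d/8$. As $d\le2$, we have $d\le C2^{-j/3}$ for all $j\le J$. Therefore $d(y)\le C\sum_j2^{-j/9}h_j(y)$, and the $L_2(\nu)$ norm of the right side is at most $C\sum_j2^{-j/9}\sqrt j$. ◇

The next lemma is proved in the Appendix.

**Lemma 6.** *Let $\mu,\mu'$ be random atomless signed measures with bounded total variation. Suppose they are measurable with respect to two $\sigma$-fields whose maximal correlation is at most $\eta\le 1$. Then*
$$[E(\mu\mu')-E\mu\,E\mu']_\infty\le C\eta^{1/16}\,\big\|[\mu]_{3/2}\big\|\,\big\|[\mu']_{3/2}\big\| .$$

## 4 Decomposition of partial sums of Markov chains

Assume (2). We may suppose that $s_k=0$ and that $q$ is smaller than any given absolute constant. Extend the chain in both directions by constant states and zero summands, and merge the intervals in groups of $40$. Call the path over the $k$-th merged interval, with its endpoints $\zeta_{k-1},\zeta_k$, *block $k$*. Let $\mathcal F_k$ be generated by the blocks $j\le k$, and $\mathcal F^k$ by the blocks $j\ge k$.

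We shall several times multiply $q$ and $\tau$ by absolute constants without renaming them. This only changes $C$ in (3). Thus the block sums $Y_k$ satisfy $P(|Y_k|>\tau)\le q$, and
$$\rho(\mathcal F_k,\mathcal F^{k+j+1})\le\eta^j,\qquad\eta=q^{32}.\tag{6}$$

The sum may contain a telescoping part, which must be removed. For bounded functions of elliptic chains this is done by the gradient lemma of [DS]. Here we need a removal that remains valid after rare events are discarded.

**Proposition 7.** *After adding a constant to $S_n$, one can write $S_n=\sum_kY_k$ with modified $Y_k$, and find indicators $I_k$, as follows. Both $Y_k$ and $I_k$ are functions of block $k$, and $Y_k=0$, $I_k=1$ for large $|k|$. With*
$$J_k=\prod_{|j-k|\le4}I_j,\qquad U_k=Y_kI_k,\qquad V_k=Y_kJ_k,\qquad\sigma_k=\|U_k\|,$$
*we have:*

*(i) $|U_k|\le\tau$, $EV_k=0$ and $P(I_k=0)\le Cq$.*

*(ii) On $\{I_k=1\}$, $P(I_{k+1}=0\mid\mathcal F_k)\le1/4$, and $P(I_j=0\mid\mathcal F_k)\le Cq$ for $j\ge k+2$. The same holds with time reversed.*

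*(iii) $\operatorname{var}\sum V_k\ge c\sum\sigma_k^2$.*

**Proof.** *Removing the telescoping part.* Let $\mathsf m(Z)=2\int_{1/4}^{3/4}F_Z^{-1}(u)\,du$ be the interquartile mean. Let $\mathsf m_k(Z)$ be the same functional of the conditional law given $\zeta_k$. Comparing quantiles gives
$$|\mathsf m(Z)-\mathsf m(Z')|\le2\int|F_Z-F_{Z'}|\le2E|Z-Z'|,\tag{7}$$
$$|\mathsf m(Z)-\mathsf m(Z')|\le16\,p\,E|Z|\qquad\text{if }P(Z\ne Z')\le p\le1/8 .\tag{8}$$
If $Z$ is a function of $\zeta_k$, then
$$\|\mathsf m_{k-1}(Z)-\mathsf m(Z)\|\le\min\big(2\eta\sup|Z|,\ \tfrac12\|Z\|\big).\tag{9}$$
The first bound follows from (7) and from (6) applied to the events $\{Z\le y\}$. For the second, truncate $Z$ at $16\|Z\|$. The bounded part contributes at most $32\eta\|Z\|$, and by (6) and (7) the rest contributes at most $(\frac14+2\eta)\|Z\|$.

Set $\phi_k=0$ for large $k$, and define $\phi_{k-1}=\mathsf m_{k-1}(Y_k+\phi_k)$ recursively. We claim that for suitable constants $e_k$ the events $E_k=\{|\phi_k-e_k|>4\tau\}$ have probability at most $161q$. Assume this for $k$, and put $Z=(\phi_k-e_k)1_{E_k^c}$ and $e_{k-1}=e_k+\mathsf m(Z)$. By the Markov and Chebyshev inequalities, (6) and (9), outside a set of probability $160q+C\eta^2$ we have
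$$P(|Y_k|>\tau\mid\zeta_{k-1})\le\tfrac1{160},\qquad P(E_k\mid\zeta_{k-1})\le\tfrac1{160},\qquad|\mathsf m_{k-1}(Z)-\mathsf m(Z)|\le\tau .$$
There, compare $Y_k+\phi_k-e_k$ with $Y_k1_{\{|Y_k|\le\tau\}}+Z$ by (8), and the latter with $Z$ by (7). We get $|\phi_{k-1}-e_{k-1}|\le\tau+2\tau+\tau$, which proves the claim.

Replace $Y_k$ by $Y_k+\phi_k-\phi_{k-1}$, $\tau$ by $13\tau$, and $q$ by $323q$. The total sum changes by a constant, and now
$$P(|Y_k|>\tau)\le q,\qquad\mathsf m_{k-1}(Y_k)=0 .\tag{10}$$

*The indicators.* Consider the following equations for functions $h_k$ of $\zeta_k$:
$$h_k=P(|Y_k|>\tau\mid\zeta_k)+P(|Y_{k+1}|>\tau\mid\zeta_k)+q^{-1}\sum_{j=k\pm1}|E(h_j\mid\zeta_k)-Eh_j| .$$
The right side is a contraction for the norm $\sup_k\|h_k\|$, with constant $2\eta/q$. The solution satisfies $\|h_k\|\le4\sqrt q$ and $Eh_k\le3q$, and it vanishes for large $|k|$. The equation gives $E(h_{k\pm1}\mid\zeta_k)\le3q+qh_k$. By iteration, $E(h_j\mid\zeta_k)\le6q+qh_k$ for all $j\ne k$.

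Let $\epsilon\le1/16$ be an absolute constant, to be chosen, and put
$$I_k=1\{|Y_k|\le\tau,\ h_{k-1}\le\epsilon,\ h_k\le\epsilon\}.$$
Markov's inequality gives $P(I_k=0)\le Cq/\epsilon$. On $\{h_k\le\epsilon\}$ it gives $P(I_{k+1}=0\mid\zeta_k)\le2\epsilon$, and $P(I_j=0\mid\zeta_k)\le Cq/\epsilon$ for $j\ge k+2$. The same bounds hold backwards in time. This proves (ii).

*The variance.* Put $Z_k=Y_kI_k$ and $w^2=\sum\|Z_k\|^2$. On $\{h_{k-1}>\epsilon\}$ we have $Z_k=0$. On the complement we apply (8) and (10). In both cases $|\mathsf m_{k-1}(Z_k)|\le32\epsilon\,E(|Z_k|\mid\zeta_{k-1})$.

We use the martingale decomposition of [SV, Pe]:
$$Z_k=EZ_k+A_{k-1}-A_k+D_k,\qquad A_k=\sum_{j>k}E(Z_j-EZ_j\mid\zeta_k),$$
where $\sum\|D_k\|^2=\operatorname{var}\sum Z_k$. Applying $\mathsf m_{k-1}$ and using (7) and (9), we get
$$\|A_{k-1}+EZ_k-\mathsf m(A_k)\|\le32\epsilon\|Z_k\|+2\|D_k\|+\tfrac12\|A_k\| .$$
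Since $A_{k-1}$ is centered, the left side dominates both $\|A_{k-1}\|$ and $|EZ_k|-2\|A_k\|$. Taking $\ell^2$ norms in $k$ bounds first $(\|A_k\|)$, then $(EZ_k)$, and then $(\|Z_k\|)$. We obtain
$$w\le C_0\epsilon w+C_0\big(\operatorname{var}\textstyle\sum Z_k\big)^{1/2},$$
with $C_0$ independent of $\epsilon$.

Let $c_k=E(Y_k\mid J_k=1)$, so that $|c_k|\le\min(\tau,2\|Z_k\|)$, and let $V_k=(Y_k-c_k)J_k$. The variable
$$V_k-Z_k+c_k=c_k(1-J_k)-Y_k(I_k-J_k)$$
depends on nine consecutive blocks, and its norm is at most $3\sqrt\epsilon\,\|Z_k\|$ for small $q$. By (6), $\operatorname{var}\sum(V_k-Z_k)\le C_1\epsilon w^2$, with $C_1$ independent of $\epsilon$. For a small absolute $\epsilon$ we conclude that $\operatorname{var}\sum V_k\ge cw^2$. Replacing $Y_k$ by $Y_k-c_k$ and $\tau$ by $2\tau$ gives (i) and (iii). ◇

Call block $k$ *bad* if $I_k=0$. Following the usual declumping idea [AGG], call a maximal interval $[a,b]$ on which $J_k=0$ a *cluster*. A cluster starts at $a$ exactly when $J_{a-1}=1$ and $I_{a+4}=0$. Whether $[a,b]$ is a cluster is decided by the blocks $a-5,\dots,b+5$.

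Let $W_{ab}=Y_a+\dots+Y_b$ if $[a,b]$ is a cluster, and $W_{ab}=0$ otherwise. Put $W_a^+=\sum_bW_{ab}$ and $W_b^-=\sum_aW_{ab}$. Then
$$S_n=\sum_kV_k+\sum_{a\le b}W_{ab}.$$
Let $\nu$ be the finite measure $\sum_{a\le b}P(W_{ab}\in\cdot\,)$ on $\mathbb R\setminus\{0\}$. From now on we use only (6) and (i)–(iii). These are symmetric in time, so every estimate has a mirror image.

**Lemma 8.** *Let $\phi$ be bounded and measurable with $\phi(0)=0$.*

*(a) $P([a,b]\text{ is a cluster})\le Cq\,4^{-(b-a)}$.*

*(b) For $r=1,2$ and $|j-k|\ge2$, $E(|U_k|^r;I_j=0)\le Cq\sigma_k^r$. For $V_k$ this holds for all $j$.*

*(c) For $j<a$, $E(\phi(W_a^+)^2;I_j=0)\le Cq\,E\phi(W_a^+)^2$.*

*(d) $\operatorname{var}\sum\phi(W_{ab})\le C\int\phi^2d\nu$.*

**Proof.** (a) The groups of nine blocks centered at $a,a+10,a+20,\dots$ form a Markov chain with maximal correlation at most $\eta$. Multiply each transition operator on both sides by the indicators of the corresponding events $\{J=0\}$. The result has $L_2$ norm at most $Cq+\eta$. So $i$ consecutive events of this kind occur together with probability at most $(Cq)^i$.

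(b) This follows from (ii).

(c) Write $W_a^+=\bar W\,I_{a-5}\cdots I_{a-1}$, where $\bar W$ is $\mathcal F^a$-measurable and vanishes unless $I_a=1$. By (ii), $E\phi(\bar W)^2\le2E\phi(W_a^+)^2$, and $E(\phi(\bar W)^2;I_j=0)\le CqE\phi(\bar W)^2$ for $j\le a-2$. For $j=a-1$ the left side of (c) is zero.

(d) Distinct clusters are disjoint. Hence the variance equals
$$\int\phi^2d\nu+2\sum_{b<a}\operatorname{cov}\big(\phi(W_b^-),\phi(W_a^+)\big)-\sum_{[a,b]\cap[a',b']\ne\emptyset}E\phi(W_{ab})\,E\phi(W_{a'b'}).$$
The covariances are controlled by (6). By (a), the last sum is at most $C\sum_{a\le a'}2^{a-a'}\|\phi(W_a^+)\|\,\|\phi(W_{a'}^+)\|$ in absolute value. Finally, $\sum_k\|\phi(W_k^\pm)\|^2=\int\phi^2d\nu$. ◇

## 5 Proofs of the main results

### 5.1 Proof of Theorem 1

Assume $\tau>0$ until the end of the proof.

**Step 1. The interpolation.** Put $N_{k,r}=\sum_{|j-k|\le10r}V_j$ and
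$$\Theta_k=(V_kN_{k,1}-EV_kN_{k,1})N_{k,2}-\tfrac12V_kN_{k,1}^2,\qquad\kappa_2=\sum_kEV_kN_{k,1},\qquad\kappa_3=2\sum_kE\Theta_k .$$
By (6) and (iii), $\kappa_2\asymp\sum\sigma_k^2$ and $|\kappa_3|\le C\tau\kappa_2$. So we can choose $h=\pm C\tau$ and $\pi\ge0$ with $\pi h^3=\kappa_3$ and $\pi h^2\le\kappa_2/3$.

Let $0\le\theta<1$ and $s=1-\theta$. Take independent Bernoulli$(\theta)$ coins $\beta_{ab}$, independent of the chain, and set
$$T=\sqrt\theta\sum_kV_k+\sum_{a\le b}\beta_{ab}W_{ab}.$$
Let $\Gamma$ be independent of $T$ and equal to the sum of three independent variables:

- a compound Poisson variable with Lévy measure $s\nu$;
- $h$ times a centered Poisson variable with parameter $(1-\theta^{3/2})\pi$;
- a centered normal variable with variance $v=\tau^2\ell+s\kappa_2-(1-\theta^{3/2})\pi h^2$.

Note that $v\ge\tau^2\ell+s\kappa_2/2$. Put $\Phi(\theta,x)=P(T+\Gamma\le x)$. The law $D=\Phi(0,\cdot)$ is infinitely divisible, and we shall prove (3) for it.

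Fix $\theta>0$ and $x$. Let $g(u)=P(u+\Gamma\le x)$ and $p=-g'\ge0$, so that $\Phi=Eg(T)$ and $\partial_x\Phi=Ep(T)$.

**Step 2. Rules for estimating errors.** Write $\langle\mu\rangle=\int g\,d\mu$. We allow derivatives of measures, with the convention $\langle\delta_u^{(j)}\rangle=g^{(j)}(u)$. Let $H$ be the convolution of $N(0,v/2)$ with the compound Poisson law of Lévy measure $s\nu/2$. Put
$$[\mu]_H=[H\mu]_{3/2},\qquad d(y)=[\delta_y-\delta_0]_H .$$
The function $d$ is even and subadditive. Convolution with a probability measure does not increase $[\cdot]_H$. Since $H^2$ is a factor of the law of $\Gamma$, (5) and the normal component give
$$|\langle\mu\mu'\rangle|\le C[\mu]_H[\mu']_H,\qquad[\delta_0^{(j)}\mu]_H\le Cv^{-j/2}[\mu]_1\quad(j\le3),\qquad d(y)\le C|y|v^{-1/2}.\tag{11}$$
Define
$$x_k^2=\sigma_k^2/v+Ed(W_k^+)^2+Ed(W_k^-)^2,\qquad z_k^2=\sum_j2^{-|j-k|/4}x_j^2 .$$
Then $x_j\le z_j\le2^{|j-k|/8}z_k$. By Proposition 5 and the lower bound for $v$,
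$$\sum_kz_k^2\le C/s.\tag{12}$$

When all indices are within bounded distance of $k$, we write $A\approx A'$ for $|A-A'|\le Cqz_k^2$. We also use the following local quantities.

- $B$ is the event that some block within distance $50$ of $k$ is bad.
- $M=\sum_{|j-k|\le30}V_j^2$.
- $\Sigma$ is the sum of $d(W_{ab})$ over the clusters meeting $[k-40,k+40]$ if there are at least two of them, and $\Sigma=0$ otherwise.

Note that $\Sigma=0$ off $B$. A cluster counted in $\Sigma$ either starts in the window with a bad block nearby on its left, or ends in the window with a bad block nearby on its right. So Lemma 8(b,c) gives
$$E(M1_B)\le Cq\,EM,\qquad\text{and}\qquad E\mathcal E\approx0\ \text{ for }\ \mathcal E=\Sigma^2+v^{-1}M1_B .\tag{13}$$

Let $L_j$ and $R_j$ be the parts of $T$ coming from the indices and clusters contained in $(-\infty,j]$ and in $[j,\infty)$, respectively. Apart from the coins, $L_j$ is $\mathcal F_{j+5}$-measurable and $R_j$ is $\mathcal F^{j-5}$-measurable. If $\mu$ depends only on $\mathcal F^{j+7}$ and on coins not used in $L_j$, then
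$$|E\langle\delta_{L_j}\mu\rangle-\langle E\delta_{L_j}\,E\mu\rangle|\le Cq^2z_j\,\big\|[\mu]_H\big\| .\tag{14}$$
To see this, write $\delta_{L_j}=\delta_0+\sum_{i\le j}(\delta_{L_i}-\delta_{L_{i-1}})$. The $i$-th difference has seminorm at most $d(\sqrt\theta V_i)+d(W_i^-)$. Average over the coins, and apply Lemma 6 and (6). The $i$-th term then contributes at most $Cq^{2(j-i+1)}x_i\|[\mu]_H\|$, and summation gives (14).

Applying (14) and then its mirror image, we get the following. If $E\mu=0$ and $\mu$ depends only on the blocks $i+7,\dots,j-7$, then
$$|E\langle\mu\,\delta_{L_i+R_j}\rangle|\le Cq^2(z_i+z_j)\,\big\|[\mu]_H\big\| .\tag{15}$$

**Step 3. Separating a cluster from its past.** Put $\alpha_{ab}=\delta_{W_{ab}}-\delta_0$. Let $(r_b)$ be either the sequence $(R_{b+1})$ or a nonrandom sequence, and let $\mu_a=\sum_b\alpha_{ab}\delta_{r_b}$. Apart from the coins, $\mu_a$ is $\mathcal F^{a-5}$-measurable. It satisfies $[\mu_a]_H\le d(W_a^+)$ and $[\mu_a]_1\le2(1-I_{a+4})$. We claim that
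$$E\big(V_k\langle\delta'_{L_i}\mu_a\rangle\big)\approx0\qquad(a-22\le i\le k-11,\ k<a),\tag{16}$$
$$E\langle\delta_{L_{a-1}}\mu_a\rangle\approx\langle E\delta_{L_{a-12}}\,E\mu_a\rangle .\tag{17}$$

By (14), the left side of (16) is $\approx E(V_kQ)$, where $Q=\int G\,d\mu_a$ and $G(u)=Eg'(L_i+u)$. By (11), $|G(u+y)-G(u)|\le Cv^{-1/2}d(y)$.

If block $a+4$ is bad, let $b$ be the right end of its cluster, and let $\hat W=Y_{a+3}+\dots+Y_b$. Define
$$\hat V=U_kI_{k-1}I_{k+1},\qquad\hat d=I_{a+3}(1-I_{a+4})\,d(\hat W),$$
$$\hat Q=I_{a+2}I_{a+3}(1-I_{a+4})\big(G(\hat W+r_b)-G(r_b)\big).$$
The variable $\hat d$ is $\mathcal F^{a+3}$-measurable. On $\{\hat d\neq0\}$ we have $P(J_{a-1}=1\mid\mathcal F^{a+3})\ge1/2$ by (ii), and there $J_{a-1}=1$ implies $W_a^+=U_a+U_{a+1}+U_{a+2}+\hat W$. Hence $\|\hat d\|\le Cz_k$. Distinguishing the cases $J_kJ_{a-1}=1$ and $J_kJ_{a-1}=0$, we also find
$$|V_kQ-\hat V\hat Q|\le Cv^{-1/2}|U_k|\Big((1-I_{a+4})\sum_{j=a}^{a+2}d(U_j)+\hat d\sum_{\substack{k-4\le j\le a+1\\|j-k|\ge2}}(1-I_j)\Big).$$
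In each term the bad block is at distance at least $2$ from both other factors. By the Cauchy–Schwarz inequality and (ii), each factor gains $C\sqrt q$. So $E(V_kQ)\approx E(\hat V\hat Q)$.

Now $|E\hat V|=|E(\hat V-V_k)|\le Cq\sigma_k$ by Lemma 8(b). Moreover, $\hat V$ is $\mathcal F_a$-measurable, and $\hat Q$ is $\mathcal F^{a+2}$-measurable once the coins are averaged. By (6), $|E\hat V\hat Q|\le C(q+\eta)\sigma_kv^{-1/2}z_k$. This proves (16).

For (17), use (13) around the index $a$. The difference $L_{a-1}-L_{a-12}$ consists of $\sqrt\theta N$, with $N=V_{a-11}+\dots+V_{a-1}$, and of clusters ending in $[a-11,a-1]$. By (11) and Taylor's formula,
$$\langle\delta_{L_{a-1}}\mu_a\rangle=\langle\delta_{L_{a-12}}\mu_a\rangle+\sqrt\theta\,N\langle\delta'_{L_{a-12}}\mu_a\rangle+O(\mathcal E).$$
Replacing $L_{a-12}$ by $L_{a-22}$ in the linear term costs another $O(\mathcal E)$. Then (13), (16) and (14) give (17).

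**Step 4. The contribution of the clusters.** We show that
$$\Big|\sum_{a\le b}E\langle\alpha_{ab}\,\delta_{L_{a-1}+R_{b+1}}\rangle-\int E\big(g(T+y)-g(T)\big)\,\nu(dy)\Big|\le Cq/s.\tag{18}$$
Apply (17) for each $a$, with $r_b=R_{b+1}$. Then apply its mirror image for each $b$, taking as the nonrandom sequence a realization of an independent copy of $(L_{a-12})_a$, and average over the copy. By (12), the first sum in (18) becomes
$$\sum_{a\le b}\langle E\alpha_{ab}\,E\delta_{L_{a-12}}\,E\delta_{R_{b+12}}\rangle+O(q/s).$$

Fix $a\le b$. Put $l=b-a$, $i=a-12$, $j=b+12$, $K=2^{l/8}z_a$, $\gamma=E\alpha_{ab}$ and $G(u)=\langle\gamma\delta_u\rangle$. The integral in (18) is the sum of $EG(T)$ over $a\le b$. By Lemma 8(a),
$$[\gamma]_1\le Cq4^{-l},\qquad[\gamma]_H\le C\sqrt q\,2^{-l}z_a .$$
By (11), $|G(u+y)-G(u)|\le C[\gamma]_Hd(y)$, $|G'|\le C[\gamma]_Hv^{-1/2}$ and $|G''|\le C[\gamma]_1/v$. By (14), the $(a,b)$ term above equals $EG(L_i+R_j)+O(q^2[\gamma]_HK)$.

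The difference $T-L_i-R_j$ consists of clusters meeting $(i,j)$ and of $\sqrt\theta N$, where $N=\sum_{i<k<j}V_k$ and $\|N\|\le C\sqrt v\,K$. By Lemma 8(a), the clusters change $EG$ by at most
$$C[\gamma]_H\sum_{a'<j}\sqrt q\,2^{-(i-a')_+}x_{a'}\le C\sqrt q\,[\gamma]_HK .$$
The term $\sqrt\theta N$ changes it by $\sqrt\theta\,E(NG'(L_i+R_j))+O([\gamma]_1K^2)$.

In this last expectation, replace $L_i+R_j$ by $L_{i-10}+R_{j+10}$. The omitted $V$'s cost $O([\gamma]_1K^2)$. An omitted cluster requires a bad block near $i$ or $j$, so by Lemma 8(b) these cost $O(q[\gamma]_HK)$. The new expectation is $O([\gamma]_1K^2)$ by (15).

The total error for $(a,b)$ is therefore at most $C([\gamma]_1K^2+\sqrt q\,[\gamma]_HK)\le Cq2^{-l/2}z_a^2$. Summing and using (12) proves (18).

**Step 5. The contribution of the bounded terms.** Fix $k$ and put
$$T_r=T-\sqrt\theta N_{k,r},\qquad T_r^\circ=L_{k-10r-1}+R_{k+10r+1},$$
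$$\Xi_1=V_k,\qquad\Xi_2=V_kN_{k,1}-EV_kN_{k,1},\qquad\Xi_3=\Theta_k-E\Theta_k .$$
For $r\le4$ we have $T_r=T_r^\circ$ off $B$. We claim that
$$E\big(\Xi_r\,g^{(r)}(T_r)\big)\approx0\qquad(r=1,2,3).\tag{19}$$
With $T_r^\circ$ in place of $T_r$ this follows from (15), because $\|\Xi_r\|\le C\tau^{r-1}\sqrt v\,z_k$ and $\tau\le\sqrt v$. For $r=2,3$ we have $|\Xi_r|\le C\tau^{r-2}(M+EM)$, so (13) allows us to pass to $T_r$.

Let $r=1$. If $V_k\ne0$, every cluster meeting $[k-10,k+10]$ starts in $(k,k+10]$ or ends in $[k-10,k)$. We assert that
$$V_k\big(g'(T_1)-g'(T_1^\circ)\big)=V_k\sum_{k<a\le k+10}\ \sum_b\beta_{ab}\langle\delta'_{L_{k-11}}\alpha_{ab}\delta_{R_{b+1}}\rangle+(\text{mirror term})+O(\mathcal E).$$
If there is exactly one such cluster, say $[a,b]$ with $a>k$, this holds because $|R_{b+1}-R_{k+11}|\le C\sqrt M$. If there are more, every term is $O(|V_k|v^{-1/2}\Sigma)$. Averaging $\beta_{ab}$ and using (16) completes the proof of (19).

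Expand the three relations (19) around $T$ by Taylor's formula, and add them with weights $1,\sqrt\theta,\theta$. This gives
$$E\big(V_kg'(T)\big)=\sqrt\theta\,E(V_kN_{k,1})\,Eg''(T)+\theta\,E\Theta_k\,Eg'''(T)+O(qz_k^2+\mathcal R_k),\tag{20}$$
where
$$\mathcal R_k=\tau^2E\Big((M+EM)\sup_{|y|\le C\tau}|p'''(T+y)|\Big).$$

To bound $\mathcal R_k$, note that for $|y|\le C\tau$ and $j=0,3$,
$$|p^{(j)}(u+y)|\le C(\ell/v)^{j/2}\big(p(u)+qv^{-1/2}\big).\tag{21}$$
For the $N(0,v)$ density this follows from $v\ge\tau^2\ell$, on treating $|u|\le2\sqrt{v\ell}$ and $|u|>2\sqrt{v\ell}$ separately. It passes to $p$, which is a mixture of translates of that density.

Off $B$ we have $|T-T_4^\circ|\le C\tau$. Using (21) and (13), then (15) with $\mu=(M-EM)\delta_0'$, and then (21) again, we get
$$E\big(Mp(T)\big)\le CE\big(Mp(T_4^\circ)\big)+Cqv^{-1/2}EM\le C\,EM\,\big(Ep(T)+qv^{-1/2}\big)+Cq^2\tau z_k^2 .$$
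Since $\tau^3(\ell/v)^{3/2}\le1$, it follows that
$$\sum_k\mathcal R_k\le C\tau^2\kappa_2(\ell/v)^{3/2}\big(\partial_x\Phi+qv^{-1/2}\big)+Cq^2/s .\tag{22}$$

**Step 6. Integration.** Differentiating in $\theta$,
$$\partial_\theta\Phi=\frac1{2\sqrt\theta}\sum_kE\big(V_kg'(T)\big)+\sum_{a\le b}E\langle\alpha_{ab}\,\delta_{L_{a-1}+R_{b+1}}\rangle+E(\partial_\theta g)(T).$$
By the choice of $\Gamma$,
$$\partial_\theta g(u)=-\int\big(g(u+y)-g(u)\big)\nu(dy)-\frac{\kappa_2}2g''(u)-\frac{\sqrt\theta\,\kappa_3}4g'''(u)+O\Big(\tau^2\kappa_2\sup_{|y|\le|h|}|p'''(u+y)|\Big).$$
The main terms cancel by (18) and (20). With (21) and (22) we obtain
$$|\partial_\theta\Phi|\le\frac{Cq}{s\sqrt\theta}+\omega(\theta)\big(\partial_x\Phi+q/\tau\big),\qquad\omega(\theta)=\frac{C\tau^2\kappa_2\,\ell^{3/2}}{\sqrt\theta\,(\tau^2\ell+s\kappa_2/2)^{3/2}} .$$
Here $\int_0^1\omega\le C\tau\ell$. Put $\theta_1=1-q^4$ and integrate along the curves $\theta\mapsto(\theta,\,x\pm\int_\theta^{\theta_1}\omega)$. This gives
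$$D(x-C\tau\ell)-Cq\ell\le\Phi(\theta_1,x)\le D(x+C\tau\ell)+Cq\ell .\tag{23}$$

**Step 7. Passing from $T+\Gamma$ to $S_n$.** Let $\theta=\theta_1$, so that $s=q^4$. Choose $y>0$ with
$$\kappa_2y^{-2}+\int\min(1,u^2/y^2)\,\nu(du)=q^{-2}.$$
If there is no such $y$, then $\kappa_2=0$ and $\nu$ has mass at most $q^{-2}$, and we set $y=0$.

With probability at least $1-2q^2$, neither a cluster removed by the coins nor a jump of the first component of $\Gamma$ exceeds $y$ in absolute value. Split off from $\Gamma$ a normal variable of variance $\tau^2\ell$. Its absolute value exceeds $2\tau\ell$ with probability at most $2q^2$. Delete this variable, and the large clusters and jumps, from $S_n-T-\Gamma$. What remains is centered, and by Lemma 8(d) its variance is at most
$$Cs\Big(\kappa_2+\int_{|u|\le y}u^2d\nu\Big)\le Cq^2y^2 .$$
Hence $P(|S_n-T-\Gamma|>y+2\tau\ell)\le Cq^2$.

By the Le Cam–Esseen inequality [Pt, Chapter III], an infinitely divisible law with Gaussian variance $\sigma^2$ and Lévy measure $\Pi$ gives any interval of length $y$ a mass at most
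$$C\Big(\sigma^2y^{-2}+\int\min(1,u^2/y^2)\,d\Pi\Big)^{-1/2}.$$
Thus $D(x+y)-D(x)\le Cq$ for all $x$. Together with (23), this proves (3).

If $\tau=0$, Proposition 7 gives $U_k=0$. Steps 1–7 then apply to this decomposition with every $\tau>0$. Letting $\tau\to0$ gives (3) for the compound Poisson law with Lévy measure $\nu$, up to the shift of $S_n$. ◇

### 5.2 Proof of Corollary 2

Put $\delta=\varepsilon/\lambda$; for the upper bound we may assume it is small. Use intervals of length $m=\lceil\lambda^{-1}\ln(1/\delta)\rceil$, completing the last one with constant states. Since $(1-\lambda)^m\le\delta\le m\varepsilon$, condition (2) holds with $q=\tau=m\varepsilon\le2\delta\ln(1/\delta)$. Theorem 1 gives the upper bound.

For the lower bound, take the stationary chain on $\{-1,1\}$ that changes state with probability $\lambda/2$. Let $X_i=\varepsilon\xi_i$ and $n=\lceil1/\lambda\rceil$. The law of $S_n/(n\varepsilon)$ is carried by $[-1,1]$ and has mass at least $1/4$ at each endpoint. Such laws form a compact set. It is disjoint from the closed set of infinitely divisible laws, because a bounded infinitely divisible variable is constant. So $\Delta(S_n/(n\varepsilon))\ge c$, and rescaling gives $\Delta(S_n)\ge c\min(n\varepsilon,1)\ge c\delta$. ◇

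### 5.3 Proof of Theorem 3 and Corollary 4

We drop the index $n$ and extend the chain by constant states. All $o(\cdot)$ terms are uniform in $j$ and in $t$ from a bounded interval around $0$. Put
$$\varphi(t)=Ee^{itS_n},\qquad\psi(t)=it\gamma_n+\int(e^{ity}-1)\,d\nu_n,\qquad u_j=E\big(e^{it(S_n-S_j)}\mid\xi_j\big),$$
and $\eta=(1-\lambda)^m=o(1)$.

For large $n$ we have $Eu_j\ne0$, and $h_j=u_j/Eu_j-1$ satisfies $\|h_j\|\le1$. This is clear for $j\ge n$. Suppose it holds for $j+m$. Then
$$u_j=Eu_{j+m}\cdot E\big(e^{itY_j}(1+h_{j+m})\mid\xi_j\big).\tag{24}$$
Split $|1+h_{j+m}|$ at a level $K$. The conditional expectation in (24) then differs from $1$, in $L_2$, by at most $\eta+K\|e^{itY_j}-1\|+4/K+3\eta$. This is at most $1/2$ for $K=16$ and large $n$, which gives the assertion for $j$.

Next we prove a moment-free analogue of the variance estimate in [Pe]. Since $u_{j-1}=E(e^{itX_j}u_j\mid\xi_{j-1})$ and $e^{itX_j}u_j$ is a function of $\xi_j$,
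$$\|u_j\|^2-\|u_{j-1}\|^2=\operatorname{var}(e^{itX_j}u_j)-\operatorname{var}u_{j-1}\ge\lambda\operatorname{var}u_{j-1}\ge\tfrac\lambda2\|h_{j-1}\|^2\|u_{j-1}\|^2 .$$
Taking logarithms and summing over $j$ gives
$$\lambda\sum_j\|h_j\|^2\le8\Lambda,\qquad\Lambda=-\ln|\varphi(t)| .\tag{25}$$

Let $e_j=e^{it(Y_j-a_j)}-1$. On $\{|Y_j|\le\delta_n\}$ we have $|e_j-it(Y_j-a_j)|=o(|e_j|)$, and $Y_j-a_j$ has integral zero over this event. The complement contributes at most $\sqrt{\delta_n}\,\|e_j\|$ to $|Ee_j|$. Hence $|Ee_j|=o(\|e_j\|)$. By (24), $Eu_j/Eu_{j+m}=e^{ita_j}(1+Ee_j+Ee_jh_{j+m})$. With logarithms continuous in $t$ and zero at $t=0$, this gives
$$\ln\frac{Eu_j}{Eu_{j+m}}=ita_j+Ee_j+O(\|e_j\|\,\|h_{j+m}\|)+o(\|e_j\|^2).$$
Over each residue class modulo $m$, the left sides add up to $\ln\varphi$. Put $A=-\operatorname{Re}\psi=(2m)^{-1}\sum\|e_j\|^2$. Averaging over the classes and using (25), we get
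$$|\ln\varphi-\psi|\le o(A)+C\sqrt{A\Lambda/(m\lambda)}=o(A+\Lambda).$$
Taking real parts shows that $\Lambda\le2A$ for large $n$. Therefore
$$\ln\varphi=\psi+o(A),\qquad|\varphi-e^\psi|\le o(A)\,e^{-A/2}=o(1).\tag{26}$$

Thus $S_n-c_n$ converges if and only if the infinitely divisible laws with exponents $\psi(t)-itc_n$ converge, and the limits agree. The conditions of Theorem 3 are the classical criterion for this convergence [GK, §19].

Corollary 4(a) is the case $G=\delta_0$, $\gamma=0$. For (b), normalize so that $\sigma_n=1$. Then (4) holds with $|Y_j|\le\delta_n$ and $a_j=0$, so $\nu_n$ is centered and carried by $[-\delta_n,\delta_n]$. Dividing the first relation in (26) by $t^2$ and letting $t\to0$ gives $\int y^2d\nu_n\to1$. Hence $\psi(t)\to-t^2/2$. ◇

## 6 Appendix

**Proof of Lemma 6.** We may assume $\eta>0$. We first show that
$$[E(\mu\mu')-E\mu\,E\mu']_\infty\le C\sqrt\eta\,\big\|[\mu]_1\big\|\,\big\|[\mu']_1\big\| .\tag{27}$$
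By the Jordan decomposition, assume $\mu,\mu'\ge0$. Split $\mathbb R$ into $m$ intervals $I$ of equal $E\mu$-mass. The half-plane $\{y+z\le x\}$ lies between the sets
$$\bigcup_II\times(-\infty,x-\sup I]\qquad\text{and}\qquad\bigcup_II\times(-\infty,x-\inf I].$$
Their $E\mu\otimes E\mu'$-measures differ by at most $E[\mu]_1E[\mu']_1/m$. On each rectangle, $E(\mu\otimes\mu')$ and $E\mu\otimes E\mu'$ differ by at most $\eta\|[\mu]_1\|\,\|[\mu']_1\|$. Taking $m=\lceil\eta^{-1/2}\rceil$ gives (27).

Now let $0<r\le1$ and $a=[\mu]_{3/2}$. Moving from left to right, cut the line each time the distribution function of $\mu$ has moved by $ra$ since the previous cut. The cuts are measurable functions of $\mu$, and they produce at most $r^{-3/2}+1$ intervals. Let $\mu_0$ have the same mass as $\mu$ on each interval, spread proportionally to a fixed normal density. (If $a=0$, let $\mu_0=0$.) Then
$$[\mu_0]_1\le2r^{-1/2}a,\qquad[\mu-\mu_0]_\infty\le4ra,\qquad[\mu_0]_{3/2}\le a .$$
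The last bound holds because the distribution function of $\mu_0$ is monotone between cuts and agrees with that of $\mu$ at the cuts. Consequently,
$$[\mu-\mu_0]_{7/4}\le[\mu-\mu_0]_\infty^{1/7}\,[\mu-\mu_0]_{3/2}^{6/7}\le Cr^{1/7}a .$$
Construct $\mu_0'$ in the same way. Apply (27) to $\mu_0,\mu_0'$, and (5) with $p=7/4$ to the remaining terms. This gives the asserted bound with the factor $C(\sqrt\eta/r+r^{1/7})$. Take $r=\eta^{7/16}$. ◇
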